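\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\rge}{\mathrm{rge}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\pmax}{\mathbb{P}_{\mathrm{max}}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
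\newcommand{\bS}{\mathbb{S}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Qac}{\mathbb{Q}^{\mathrm{ac}}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\hp}{\mathfrak{p}}
\newcommand{\hq}{\mathfrak{q}}
\newcommand{\hr}{\mathfrak{r}}
\newcommand{\powerset}{\mathscr{P}}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\begin{document}

\title[PFA is weaker than a Woodin limit of Woodin cardinals]{The Proper Forcing Axiom is weaker than a Woodin limit of Woodin cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Blue, Larson and Sargsyan forced the Axiom of Choice over a minimal Nairian model and showed that square fails everywhere in the extension. We show that the same extension satisfies the Proper Forcing Axiom. Thus
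\begin{enumerate}
\item $\PFA$ has strictly lower consistency strength than a Woodin limit of Woodin cardinals, so it is not equiconsistent with a supercompact cardinal, and
\item $\PFA$ is consistent with Woodin's axiom $(*)^{++}$ and with the failure of the HOD Hypothesis.
\end{enumerate}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nairian models, introduced by Blue, Larson and Sargsyan \cite{BLS1}, are built inside a model of determinacy from its $\HOD$ and its countable sequences of ordinals. The one of height $\xi$ is $L_\xi(\mH,\bigcup_{\alpha<\xi}\alpha^\omega)$, where $\mH$ is the hod premouse whose universe is $V_\Theta^{\HOD}$. Throughout the paper the ambient universe $V$ satisfies
\[
\ZF+\AD_{\bR}+\text{``$\Theta$ is regular''}+\mathsf{HPC}+V=L(\powerset(\bR)),\tag{$\dagger$}
\]
where $\mathsf{HPC}$ is Steel's Hod Pair Capturing \cite{SteelCom}. This is the hypothesis of \cite[Theorem 1.3]{BLS2}. It implies $\mathsf{DC}$ and $\AD^+$.

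\begin{definition}[{\cite[Definition 1.1]{BLS2}}]
The Nairian model $N$ of height $\xi$ is \textbf{minimal} if
\begin{enumerate}
\item $N\models\ZF$, and $\Theta^N$ is a member of the Solovay sequence below $\Theta$,
\item in $\HOD$, $\xi$ is an inaccessible limit of cardinals that are strong up to the member of the Solovay sequence following $\Theta^N$, and
\item in $\HOD$, no inaccessible cardinal below $\xi$ is a limit of ${<}\xi$-strong cardinals.
\end{enumerate}
\end{definition}

In \cite{BLS2}, Blue, Larson and Sargsyan force over such an $N$ with $\pmax$, and then with a class iteration $\Qac$ that wellorders the universe. Their main theorem says that the extension satisfies $\ZFC$, that $\square(\gamma)$ fails there whenever $\gamma$ has cofinality above $\omega_1$, and that its uncountable regular cardinals are all $\omega$-strongly measurable in $\HOD$. These failures of square are consequences of $\PFA$, by a theorem of Todor\v{c}evi\'c \cite{To84}. We prove that $\PFA$ itself holds.

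\begin{theorem}\label{thm:main}
Assume $(\dagger)$, and let $N$ be a minimal Nairian model. If $G*H\subseteq\pmax*\Qac$ is $N$-generic, then
\[N[G*H]\models\ZFC+\PFA.\]
\end{theorem}

The proof builds on the structure theory of $N$ from \cite{BLS1,BLS2} and on Steel's theory of hod pairs. The statements we take from these sources are listed in \S\ref{sec:prelim}.

Baumgartner obtained $\PFA$ from a supercompact cardinal, and it has long been conjectured that this hypothesis is optimal. Viale and Wei\ss{} \cite{VW11} showed that the usual iterations need at least a strongly compact cardinal. The known lower bounds are much smaller. They include $\AD^{L(\bR)}$ (Steel \cite{St05}), a model with proper classes of strong and Woodin cardinals (Jensen, Schimmerling, Schindler and Steel \cite{JSSS}), and a model of the Largest Suslin Axiom (Sargsyan and Trang \cite{LSA}).

Fragments of forcing axioms have been forced over models of determinacy since Woodin \cite{Wo10} obtained $\MM^{++}(\mathfrak c)$ in this way. The failure of $\square_{\omega_2}$ was added in \cite{CLSSSZ}, failures of square at finitely many $\omega_n$ in \cite{BLS1}, and the failure of square everywhere in \cite{BLS2}. Mohammadpour and Sargsyan \cite{MS} have since forced dense ideals on all uncountable regular cardinals over $N$. They also report that Blue, Sargsyan and Trang have forced the Strong Reflection Principle at $\omega_3$ over Nairian models. As far as we know, Theorem \ref{thm:main} is the first result of this kind to reach the whole of $\PFA$.

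Sargsyan has shown that $(\dagger)$, together with the existence of a minimal Nairian model, is consistent relative to a Woodin limit of Woodin cardinals (see \cite[\S1]{BLS1}, \cite[\S1]{BLS2} and \cite[\S1]{MS}). So Theorem \ref{thm:main} refutes the conjecture above.

\begin{corollary}\label{cor:strength}
If $\ZFC+$``there is a Woodin limit of Woodin cardinals'' is consistent, then $\ZFC+\PFA$ is consistent and has strictly lower consistency strength.
\end{corollary}

The same upper bound then applies to every consequence of $\PFA$, such as the principles $\mathsf{ITP}(\omega_2)$ and $\mathsf{ISP}(\omega_2)$ of \cite{VW11}. Neeman and Trang derived an inner model with a Woodin limit of Woodin cardinals from $\PFA$ and one Woodin cardinal (see \cite[\S1]{BLS2}). Corollary \ref{cor:strength} shows that the Woodin cardinal cannot be dropped from their hypothesis.

Since our model is the one from \cite{BLS2}, it keeps the properties established there. Recall that $(*)^{++}$ asserts that there are $\Gamma\subseteq\powerset(\bR)$ with $L(\Gamma,\bR)\models\AD^+$ and an $L(\Gamma,\bR)$-generic $G\subseteq\pmax$ such that $\powerset(\bR)\subseteq L(\Gamma,\bR)[G]$.

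\begin{corollary}\label{cor:more}
The model of Theorem \ref{thm:main} satisfies $\PFA+\MM^{++}(\mathfrak c)+(*)^{++}$. Under the hypotheses of \cite[Corollary 3.5]{BLS2}, it also satisfies that every uncountable regular cardinal is $\omega$-strongly measurable in $\HOD$, so the HOD Hypothesis fails in it.
\end{corollary}

\subsection{Problems}

The natural strengthening of Theorem \ref{thm:main} is one that we have not been able to prove.

\begin{question}
Does $N[G*H]$ satisfy $\MM$, or even $\MM^{++}$?
\end{question}

Properness is used once, in Lemma \ref{lem:proper}, to get a generic condition for a countable model that lies in $V$. The ordinals of that model come from an iterate of a hod pair. A poset that merely preserves stationary subsets of $\omega_1$ supplies suitable countable models only in its own extension, and we do not know that these come from iterates.

\begin{question}
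Is $\PFA$ equiconsistent with the failure of $\square_\kappa$ at all uncountable $\kappa$?
\end{question}

\subsection{Reader's guide}

A poset that is proper in $N[G*H]$ has no reason to be proper in $V[G*H]$, which has more dense sets. So we cannot appeal to a forcing axiom in the larger model. Instead we build the required filter from $\omega_1$ many countable pieces.

\medskip\noindent
(1) Assuming that $\PFA$ fails, \S\ref{sec:coding} collects the offending three-step iterations $\pmax*\dot\bQ*\dot\bP$ into one preorder $\bS$, and attaches to it a Vop\v{e}nka algebra in $\mH$.

\medskip\noindent
(2) \S\ref{sec:positions} defines \emph{positions}. A position consists of an iterate of a fixed hod pair and a countable subset of $\bS$ that is generic over it. Increasing countable sequences of positions have limits.

\medskip\noindent
(3) \S\ref{sec:ext1} uses properness to show that densely many positions can be extended, with the old $\omega_1$ placed in a prescribed stationary set.

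\medskip\noindent
(4) \S\ref{sec:ext2} contains the main point: \emph{every} position can be so extended. A hod mouse computes its own strategy in its generic extensions, so a failure to extend would be forced by a single condition. This contradicts (3).

\medskip\noindent
(5) \S\ref{sec:final} extends $\omega_1$ many times. The first coordinates of the result lie in a $\pmax$ generic by \S\ref{sec:absorb}, the second coordinates have a lower bound, and the third coordinates generate the filter.

\medskip
Several tools are borrowed. The Vop\v{e}nka algebra on finite sequences and $\bR$-genericity iterations are due to Woodin, and the ranges of direct limit maps are the iteration sets of \cite[\S12]{BLS2}. Lemma \ref{lem:capture} is the usual derived model argument from the analysis of $\HOD$. Lemma \ref{lem:absorb} is a form of Woodin's theorem that a $\pmax$ extension is generated by any of its new subsets of $\omega_1$.

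\section{Preliminaries}\label{sec:prelim}

Assume $(\dagger)$ and fix a minimal Nairian model $N$ of height $\xi$. Then $\bR\subseteq N$, $\xi<\Theta$, and the universe of $\mH|\xi$ is $V_\xi^{\HOD}$.

\subsection{The Nairian model}

\begin{theorem}[Blue--Larson--Sargsyan]\label{thm:BLS}\
\begin{enumerate}
\item $V_\xi^{\HOD}\subseteq N$, and every ordinal definable subset of a member of $N$ is in $N$.
\item If $x\in N$, then $x^\omega\subseteq N$. If $G\subseteq\pmax$ is $V$-generic and $x\in N[G]$, then every function from $\omega_1$ to $x$ in $V[G]$ is in $N[G]$.
\item Over $N$, $\pmax$ forces that the full support class iteration $\Qac$ of \cite[Theorem 8.7]{BLS2} is ${<}\omega_2$-directed closed, adds no subsets of $\omega_2$, and forces $\ZFC$.
\end{enumerate}
\end{theorem}

For (1), see \cite[\S10]{BLS1} and \cite[\S12]{BLS2}. For (2), see \cite[Theorem 1.3(11) and \S14]{BLS2}. For (3), see \cite[\S2, \S8 and Part 2]{BLS2}.

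Call $x\in N$ \textbf{$\mH$-definable} if it is definable in some $V_\alpha^N$ from a parameter in $\mH|\xi$. By reflection, any set definable in $N$ from $\mH$-definable parameters is $\mH$-definable.

\begin{lemma}\label{lem:codes}
Every $\mH$-definable set $x$ is the range of an $\mH$-definable function whose domain is a subset of $\lambda^\omega$, for some $\lambda<\xi$.
\end{lemma}

\begin{proof}
Take a limit ordinal $\lambda$ such that $x$ is contained in level $\lambda$ of the construction of $N$. This level is definable in $N$ from an initial segment of $\mH|\xi$. Each of its elements is definable over it from finitely many ordinals and $\omega$-sequences of ordinals below $\lambda$. Code the formula and the parameters by one member of $\lambda^\omega$.
\end{proof}

\subsection{Hod pairs}

Hod pairs are countable least branch hod pairs in the sense of \cite{SteelCom}. A \textbf{complete iterate} of a hod pair is the last model of a countable iteration by its strategy that does not drop on the main branch, equipped with the tail strategy. We write $\hq\preceq\hr$ if $\hr$ is a complete iterate of $\hq$, and $\pi_{\hq,\hr}$ for the iteration map. The models of $\hq$ and $\hr$ are denoted by $\cQ$ and $\cR$.

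\begin{theorem}[Steel \cite{SteelCom,MPSC}, with \cite{SS}]\label{thm:hod}
There are a hod pair $\hp^+=(\cP^+,\Sigma^+)$ and ordinals $\nu<\mu$ in $\cP^+$ with the following properties, where $\hp=\hp^+|\nu$ and $\cF$ is the set of complete iterates of $\hp$.
\begin{enumerate}
\item $\cP^+\models\ZFC+$``$\nu$ is Woodin and $\mu$ is the least limit of Woodin cardinals above $\nu$''.
\item $(\cF,\preceq)$ is directed and its iteration maps commute. The direct limit of a chain $\hq_0\preceq\hq_1\preceq\cdots$ in $\cF$ is a complete iterate of each $\hq_n$, via the direct limit maps.
\item The direct limit of $\cF$ is $\mH|\theta$ for some $\theta>\xi$.
\item Iterations of $\hp$ and of its iterates lift to iterations of $\hp^+$ and of its iterates. Thus each $\hq\in\cF$ has a \textbf{lift} $\hq^+\succeq\hp^+$ with $\hq=\hq^+|\pi_{\hp^+,\hq^+}(\nu)$. If $\hq\preceq\hr$, then $\hr$ has a lift $\hr^+\succeq\hq^+$ such that $\pi_{\hq^+,\hr^+}$ extends $\pi_{\hq,\hr}$.
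\item \textup{(Generic interpretability.)} There is a formula $\vartheta$ with the following property. Suppose $(\mathcal W,\Lambda)$ is a complete iterate of $\hp^+$ with iteration map $\pi$, $\pi(\nu)<\eta<\pi(\mu)$, and $g\in V$ is $\Coll(\omega,\eta)$-generic over $\mathcal W$. Then $\vartheta$ defines in $\mathcal W[g]$, from $\pi(\nu)$, the restriction of $\Lambda_{\mathcal W|\pi(\nu)}$ to $\mathrm{HC}^{\mathcal W[g]}$.
\end{enumerate}
\end{theorem}

To obtain $\hp^+$ from the analysis of $\HOD$, let $\theta=\theta_{\alpha+1}>\xi$ be a successor member of the Solovay sequence. It is a cutpoint Woodin cardinal of $\mH$. Take a hod pair whose direct limit is $\mH|\theta_{\alpha+\omega+1}$ and in which $\theta$ has a preimage $\nu$. Clause (5) is from \cite[\S11.1]{SteelCom}. Formulas interpreted in a generic extension of a premouse may refer to that premouse and its predicates.

\begin{notation}
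For $\hq\in\cF$, let $\pi_{\hq,\infty}\colon\cQ\to\mH|\theta$ be the direct limit map, and let $Y_\hq$ be its range. For $x\in Y_\hq$, let $x_\hq=\pi_{\hq,\infty}^{-1}(x)$. A transitive set $U\models\ZF$ is \textbf{adequate for} $\hq$ if $\bR\subseteq U$ and $\hq\in U$.
\end{notation}

\begin{remark}\label{rem:adequate}
Suppose $U$ is adequate for $\hq$. Then $U$ contains every complete iterate $\hr$ of $\hq$, so it computes $\mH|\theta$ and the maps $\pi_{\hr,\infty}$ correctly. Every $\omega$-sequence of ordinals below $\theta$ has its range inside some $Y_\hr$, and therefore belongs to $U$. So $U$ also computes $N$ correctly from $\hq$ and $\xi$. The definitions involved do not depend on $U$ or $\hq$.
\end{remark}

\begin{lemma}\label{lem:capture}
For every formula $\varphi$ there is a formula $\varphi^*$ with the following property. Suppose that $\hq^+$ is a lift of $\hq\in\cF$, that $\nu'$ and $\mu'$ are the images of $\nu$ and $\mu$ in its model $\cQ^+$, that $h\in V$ is $\cQ^+$-generic for a poset in $\cQ$, and that $x\in\cQ[h]$. Then for some $U$ adequate for $\hq$,
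\[\cQ^+[h]\models\varphi^*(x,\nu',\mu')\iff U\models\varphi(\hq,x).\]
\end{lemma}

\begin{proof}
In an extension of $\cQ^+[h]$ by $\Coll(\omega,{<}\mu')$, let $\bR^*$ be the set of reals added at bounded stages. Let $\Psi$ be the union of the sets that $\vartheta$ defines from $\nu'$ at those stages. The formula $\varphi^*$ says that $L(\bR^*,\Psi)\models\varphi((\cQ^+|\nu',\Psi),x)$ is forced.

In $V^{\Coll(\omega,\bR)}$, form an $\bR$-genericity iteration $\cQ^+=\cQ_0\to\cQ_1\to\cdots\to\cQ_\omega$ above $\nu'$, using the Woodin cardinals between $\nu'$ and $\mu'$ (see \cite[\S7]{OIMT}). Each finite part of it is in $V$ and is by the strategy of $\hq^+$. The limit $\cQ_\omega$ is wellfounded, and the iteration maps extend to the models $\cQ_n[h]$. Finally, there is a generic $g$ over $\cQ_\omega[h]$ for the collapse below the image of $\mu'$ whose $\bR^*$ is $\bR^V$.

Each bounded part of $g$ is in $V$. For all large $n$ it is generic over $\cQ_n[h]$, and the map from $\cQ_n[h]$ to $\cQ_\omega[h]$ extends over it. As the iteration is above $\nu'$, the strategy induced on $\cQ$ at each finite stage is that of $\hq$. So by Theorem \ref{thm:hod}(5), the $\Psi$ of $\cQ_\omega[h][g]$ is the strategy of $\hq$. Hence the $L(\bR^*,\Psi)$ of that model is a set $U\in V$ adequate for $\hq$. The equivalence follows from the homogeneity of the collapse and the elementarity of the map $\cQ^+[h]\to\cQ_\omega[h]$, which fixes $x$.
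\end{proof}

\subsection{The forcing \texorpdfstring{$\pmax$}{Pmax}}

We recall what we need from \cite[Chapters 4 and 9]{Wo10}; see also \cite{La10}. A condition has the form $p=\langle(M_p,I_p),a_p\rangle$. Here $M_p$ is a countable transitive model of enough of $\ZFC+\mathsf{MA}_{\aleph_1}$, $I_p$ is a normal ideal on $\omega_1^{M_p}$ in $M_p$, and $(M_p,I_p)$ is iterable. The set $a_p\in\powerset(\omega_1)^{M_p}$ satisfies $M_p\models\omega_1=\omega_1^{L[a_p,x]}$ for some real $x\in M_p$.

We have $p'<p$ if $p\in\mathrm{HC}^{M_{p'}}$ and $M_{p'}$ contains an iteration $j\colon(M_p,I_p)\to(M^*,I^*)$ with $j(a_p)=a_{p'}$ and $I^*=I_{p'}\cap M^*$. An iteration of $(M_p,I_p)$ is determined by the image of $a_p$, so $j$ is unique. We call it $j_{p,p'}$. Its length is $\omega_1^{M_{p'}}$. For each $\alpha<\omega_1$, the conditions $p$ with $\omega_1^{M_p}>\alpha$ are dense.

Suppose $g\subseteq\pmax$ is directed and $\sup_{p\in g}\omega_1^{M_p}=\omega_1$. For $p\in g$, the iterations $j_{p,p'}$ with $p'<p$ in $g$ extend one another. They form an iteration
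\[j^g_p\colon(M_p,I_p)\to(M^g_p,I^g_p)\]
of length $\omega_1$ that sends $a_p$ to $A_g=\bigcup_{p'\in g}a_{p'}$. If $p'<p$ are in $g$, then $j^g_p=j^g_{p'}\circ j_{p,p'}$. In particular, $j^g_p(E)\cap\omega_1^{M_{p'}}=j_{p,p'}(E)$ for $E\in\powerset(\omega_1)^{M_p}$. As with any iteration of length $\omega_1$, the members of $I^g_p$ are nonstationary.

\begin{theorem}[Woodin]\label{thm:pmax}
Let $G\subseteq\pmax$ be $V$-generic. Then $V[G]$ has no new reals, and in $V[G]$
\begin{enumerate}
\item $\bR$ and $\powerset(\omega_1)$ are wellorderable,
\item every member of $H(\omega_2)$ is in $M^G_p$ for all sufficiently strong $p\in G$, and
\item $I^G_p=\NS_{\omega_1}\cap M^G_p$ for all $p\in G$.
\end{enumerate}
\end{theorem}

\section{Absorbing directed sets into \texorpdfstring{$\pmax$}{Pmax} generics}\label{sec:absorb}

\begin{lemma}\label{lem:absorb}
Let $G\subseteq\pmax$ be $V$-generic. Suppose that in $V[G]$,
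\begin{enumerate}
\item $g\subseteq\pmax$ is directed and $\sup_{p\in g}\omega_1^{M_p}=\omega_1$, and
\item $j^g_p(E)$ is stationary whenever $p\in g$ and $E\in\powerset(\omega_1)^{M_p}\setminus I_p$.
\end{enumerate}
Then there is a $V$-generic $G^*\subseteq\pmax$ such that $g\subseteq G^*$ and $V[G^*]=V[G]$.
\end{lemma}

\begin{proof}
We first check that $I^g_p=\NS_{\omega_1}\cap M^g_p$ for $p\in g$. Let $Z\in M^g_p$ be an $I^g_p$-positive subset of $\omega_1$. For a sufficiently strong $p'\in g$ we have $Z=j^g_{p'}(Z')$, where $Z'$ is a positive set of the last model of $j_{p,p'}$. Since $p'<p$, the set $Z'$ is $I_{p'}$-positive. So $Z$ is stationary by (2).

Fix $p_0\in g$, and choose $r\in G$ with $M^g_{p_0}\in M^G_r$. Then $A_g\in M^G_r$, and $M^G_r$ satisfies that $\omega_1=\omega_1^{L[A_g,x]}$ for some real $x$. Strengthening $r$ inside $G$, we may assume that $A_g=j^G_r(b)$ for some $b\in M_r$. Then $r^*=\langle(M_r,I_r),b\rangle$ is a condition. For $u<r$, let
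\[\sigma(u)=\langle(M_u,I_u),j_{r,u}(b)\rangle.\]
The map $\sigma$ is in $V$, and it is an isomorphism from the conditions below $r$ onto the conditions below $r^*$. Indeed, by the uniqueness of iterations, its inverse is given by the same formula with the roles of $a_r$ and $b$ exchanged. So $\sigma[G]$ generates a $V$-generic filter $G^*$ with $V[G^*]=V[G]$.

Let $p\in g$. Choose $u<r$ in $G$ such that $p\in\mathrm{HC}^{M_u}$ and the iteration $j^g_p$ is in $M^G_u$. By the first paragraph and Theorem \ref{thm:pmax}(3), $I^g_p=I^G_u\cap M^g_p$. Also $j^g_p(a_p)=A_g=j^G_u(j_{r,u}(b))$. Since $j^G_u$ is elementary and fixes $p$, it follows that $M_u$ contains an iteration witnessing $\sigma(u)<p$. Hence $p\in G^*$.
\end{proof}

\section{Coding the counterexamples}\label{sec:coding}

Choice fails in the intermediate extensions of $N$, so we fix a formulation of properness that passes down to them.

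\begin{definition}
Let $\bP$ be a poset and let $Z=\bP\cup\powerset(\bP)$. A function $F\colon Z^{<\omega}\to Z$ is a \textbf{properness witness} for $\bP$ if, whenever $c\subseteq Z$ is countable and closed under $F$ and $u\in c\cap\bP$, there is $u'\leq u$ such that $D\cap c$ is predense below $u'$ for every dense $D\in c$.
\end{definition}

In $\ZFC$, a poset is proper if and only if it has a properness witness.

\begin{definition}
A \textbf{counterexample} is a tuple $w=(\dot\bQ,r,\dot\bP,\dot F,\dot D)\in N$ such that, in $N$, $\dot\bQ$ is a $\pmax$-name for a ${<}\omega_2$-directed closed poset, and $r\in\pmax*\dot\bQ$ forces that
\begin{enumerate}
\item $\dot\bP$ is a poset and $\dot F$ is a properness witness for it,
\item $\dot D$ is an $\omega_1$-sequence of dense subsets of $\dot\bP$, and
\item no directed subset of $\dot\bP$ meets every $\dot D(\alpha)$.
\end{enumerate}
We let $\mathbb I_w$ be the set of $(p,\dot q,\dot u)\in\pmax*\dot\bQ*\dot\bP$ with $(p,\dot q)\leq r$.
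\end{definition}

\begin{theorem}\label{thm:none}
There is no counterexample.
\end{theorem}

The proof ends in \S\ref{sec:final}. Until then we assume that a counterexample exists.

Consider all tuples $(w,p,\dot q,\dot u,\langle E_m:m<\omega\rangle)$ such that $w$ is a counterexample of least rank, $(p,\dot q,\dot u)\in\mathbb I_w$, and $\langle E_m:m<\omega\rangle$ enumerates $\powerset(\omega_1)^{M_p}\setminus I_p$. They form a set that is definable in $N$. By Lemma \ref{lem:codes}, this set is the range of an $\mH$-definable function $e$ with domain $\bS\subseteq\lambda^\omega$.

\begin{notation}
For $s\in\bS$, write
\[e(s)=(w(s),p(s),\dot q(s),\dot u(s),\langle E_m(s):m<\omega\rangle),\]
and call $(p(s),\dot q(s),\dot u(s))$ the \textbf{triple} of $s$.
\begin{enumerate}
\item We preorder $\bS$ by letting $s'\leq s$ if $w(s')=w(s)$ and the triple of $s'$ extends the triple of $s$.
\item For $\alpha<\omega_1$, $\bD_\alpha$ is the set of $s$ such that $(p(s),\dot q(s))$ forces $\dot u(s)\in\dot D(\alpha)$, where $\dot D$ is the last entry of $w(s)$. It is dense in $\bS$ and belongs to $N$.
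\item $T$ is the set of nonempty finite sequences from $\bS$ whose entries have a common lower bound.
\end{enumerate}
\end{notation}

We now define the Vop\v{e}nka algebra. Let $\langle A_\beta:\beta<\gamma\rangle$ list the nonempty $\mH$-definable subsets of $T$ whose members all have the same length. We list them without repetition, in the order of their $\mH$-least definitions, and we write $n(\beta)$ for the length of the members of $A_\beta$.

This list is ordinal definable. By Theorem \ref{thm:BLS}(1), the wellorder it induces on a subset of $\powerset(T)^N$ is in $N$, so $\gamma<\xi$. The sequence of least definitions is in $\HOD$, where $\xi$ is inaccessible, so it is in $\mH|\xi$. Hence the list is itself $\mH$-definable.

\begin{definition}
$\bB$ is the partial order on $\gamma$ in which $\beta'\leq_\bB\beta$ if $n(\beta')\geq n(\beta)$ and $t\rest n(\beta)\in A_\beta$ for all $t\in A_{\beta'}$. For $n,i<\omega$, $C_{n,i}$ is the set of $\beta$ such that $n(\beta)>n$ and the ordinal $t(n)(i)$ is the same for all $t\in A_\beta$.
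\end{definition}

Each $C_{n,i}$ is dense in $\bB$, because ordinals may be used as parameters. Being ordinal definable, $\bB$ and $\langle C_{n,i}:n,i<\omega\rangle$ are in $\mH|\xi$. So is every subset of $\bB$ that lies in $\mH$.

\begin{lemma}\label{lem:vopenka}
If $D\in\mH$ is dense in $\bB$, then every $t\in T$ has an extension in $\bigcup_{\beta\in D}A_\beta$.
\end{lemma}

\begin{proof}
Fix $n$. The set of $t\in T$ of length $n$ with no such extension is $\mH$-definable. If it is nonempty, then it is some $A_{\beta_0}$. Take $\beta\leq_\bB\beta_0$ in $D$ and $t'\in A_\beta$. Then $t'\rest n\in A_{\beta_0}$, a contradiction.
\end{proof}

Let $z\in\mH|\xi$ be a tuple consisting of $\bB$, $\langle C_{n,i}:n,i<\omega\rangle$, and parameters that define $e$ and $\langle A_\beta:\beta<\gamma\rangle$ in $N$. Replacing $\hp$ by a complete iterate and $\hp^+$ by its lift, we assume from now on that $\xi,z\in Y_\hp$.

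\section{Positions}\label{sec:positions}

For $K\subseteq\bS$, let $\hgt(K)=\sup\{\omega_1^{M_{p(s)}}:s\in K\}$.

\begin{definition}\label{def:position}
A \textbf{position} is a pair $(\hq,K)$ such that $\hq\in\cF$, $K$ is a nonempty countable directed subset of $\bS$, and
\begin{enumerate}
\item $K\cap\bD_\alpha\neq\emptyset$ for all $\alpha<\hgt(K)$,
\item whenever $t\in T\cap K^{<\omega}$ and $D\in Y_\hq$ is dense in $\bB$, there are $\beta\in D\cap Y_\hq$ and $t'\in A_\beta\cap K^{<\omega}$ such that $t'$ extends $t$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:extension}
Suppose $(\hq,K)$ is a position, $s\in K$ and $m<\omega$. An \textbf{$(s,m)$-extension} of $(\hq,K)$ is a position $(\hr,L)$ such that $\hq\preceq\hr$, $K\subseteq L$, and for some $s'\in L$,
\[p(s')<p(s)\quad\text{and}\quad\hgt(K)\in j_{p(s),p(s')}(E_m(s)).\]
\end{definition}

The last requirement implies that $\hgt(K)<\hgt(L)$.

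\begin{lemma}\label{lem:limit}
Suppose $(\hq_n,K_n)$ are positions with $\hq_n\preceq\hq_{n+1}$ and $K_n\subseteq K_{n+1}$ for all $n<\omega$. Let $\hq$ be the direct limit of the $\hq_n$. Then $(\hq,\bigcup_nK_n)$ is a position.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:hod}(2), $\hq\in\cF$ and $Y_\hq=\bigcup_nY_{\hq_n}$. So each instance of either clause of Definition \ref{def:position} is already met by some $(\hq_n,K_n)$.
\end{proof}

Let $\fA$ be the least level of $L(\bR,\hp)$ that is adequate for $\hp$; there is one by Lemma \ref{lem:capture}. By minimality, $\fA$ is a surjective image of $\bR$. A \textbf{hull} is a countable $\rho\prec\fA$ with $\hp,\xi,z\in\rho$. By Remark \ref{rem:adequate}, every hull has $\cF$, $N$ and the objects of \S\ref{sec:coding} as elements.

Given a hull $\rho$, choose an $\omega$-chain cofinal in the countable directed set $\cF\cap\rho$, and let $\hq_\rho$ be its direct limit. Then $\hq\preceq\hq_\rho$ for all $\hq\in\cF\cap\rho$, and
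\[Y_{\hq_\rho}=\bigcup_{\hq\in\cF\cap\rho}Y_\hq=\rho\cap\mH|\theta.\]
Call $L\subseteq\bS\cap\rho$ \textbf{$\rho$-generic} if it is directed, is upward closed in $\bS\cap\rho$, and meets every dense subset of $\bS$ that lies in $\rho\cap N$. It is essential that only dense sets from $N$ are required.

\begin{lemma}\label{lem:hull}
If $\rho$ is a hull and $L$ is $\rho$-generic, then $(\hq_\rho,L)$ is a position and $\hgt(L)=\rho\cap\omega_1$.
\end{lemma}

\begin{proof}
Since $L\subseteq\rho$, we have $\hgt(L)\leq\rho\cap\omega_1$. For $\alpha\in\rho\cap\omega_1$, both $\bD_\alpha$ and $\{s:\omega_1^{M_{p(s)}}>\alpha\}$ are dense sets in $\rho\cap N$. This gives the value of $\hgt(L)$ and clause (1) of Definition \ref{def:position}.

For clause (2), let $t\in T\cap L^{<\omega}$, and let $D\in\rho\cap\mH|\theta$ be dense in $\bB$. Let $D'$ be the set of $s\in\bS$ such that either
\begin{itemize}
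\item $t^\frown\langle s\rangle\notin T$, or
\item there are $\beta\in D$ and $t'\in A_\beta$ such that $t'$ extends $t$ and $s$ is below every entry of $t'$.
\end{itemize}
Then $D'$ is dense: if $t^\frown\langle s\rangle\in T$, extend it by Lemma \ref{lem:vopenka} and take a lower bound of the result. Since $D\in\mH|\xi\subseteq N$, we have $D'\in\rho\cap N$.

Take $s\in L\cap D'$. As $L$ is directed, the second alternative holds. By elementarity it has witnesses $\beta,t'\in\rho$. Then $\beta\in Y_{\hq_\rho}$, and the entries of $t'$ are in $L$ because they are in $\rho$ and above $s$.
\end{proof}

\section{Extension I: densely many positions can be extended}\label{sec:ext1}

\begin{lemma}\label{lem:proper}
Suppose $s_0\leq s$ in $\bS$, $m<\omega$, and $y\subseteq\fA$ is countable. Then there are a hull $\rho\supseteq y$ and $s'\leq s_0$ such that
\begin{enumerate}
\item $D\cap\rho$ is predense below $s'$ for every dense $D\subseteq\bS$ in $\rho\cap N$, and
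\item $p(s')<p(s)$ and $\rho\cap\omega_1\in j_{p(s),p(s')}(E_m(s))$.
\end{enumerate}
\end{lemma}

\begin{proof}
We find $\rho,s'\in V$ by working in a generic extension. Let $w=w(s_0)=(\dot\bQ,r,\dot\bP,\dot F,\dot D)$. Let $G*H\subseteq\pmax*\dot\bQ$ be $V$-generic with $(p(s_0),\dot q(s_0))\in G*H$, and let $\bQ$, $\bP$ and $F$ be the interpretations of the names.

The set $E=j^G_{p(s)}(E_m(s))$ is stationary in $V[G]$. In $V[G]$, the poset $\bQ$ is wellorderable, and it is countably closed by Theorem \ref{thm:BLS}(2). So $H$ adds no reals and $E$ remains stationary in $V[G*H]$.

For $d\in\bS$ with $w(d)=w$, write $u(d)=\dot u(d)^{G*H}$. For a dense $D\subseteq\bS$ in $N$, let
\[D^\circ=\{d\in D:w(d)=w\text{ and }(p(d),\dot q(d))\in G*H\},\qquad D^*=\{u(d):d\in D^\circ\}.\]
Then $D^*$ is a dense subset of $\bP$ in $N[G*H]$. Let $Z=\bP\cup\powerset(\bP)^{N[G*H]}$, and fix a set $R\in N$ of names such that every member of $Z$ has a name in $R$. For $\rho\subseteq\fA$, let
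\[c(\rho)=Z\cap\{\tau^{G*H}:\tau\in R\cap\rho\}.\]

The set $\fA$ is wellorderable in $V[G*H]$. So in that model there are countably many finitary functions on $\fA$ such that every countable $\rho$ closed under them has the following properties.
\begin{enumerate}
\item[(a)] $\rho\prec\fA$ and $y\cup\{\hp,\xi,z\}\subseteq\rho$.
\item[(b)] $c(\rho)$ contains $u(s_0)$ and is closed under $F$.
\item[(c)] For every dense $D\in\rho\cap N$, we have $D^*\in c(\rho)$, and every member of $D^*\cap c(\rho)$ is $u(d)$ for some $d\in D^\circ\cap\rho$.
\end{enumerate}
Choose such a $\rho$ with $\rho\cap\omega_1\in E$. Since $\fA$ is a surjective image of $\bR$ and no reals were added, $\rho$ is in $V$ and is countable there. So $\rho$ is a hull. By Theorem \ref{thm:BLS}(2), $R\cap\rho$ has an enumeration in $N$. Hence $c(\rho)$ is a countable set of $N[G*H]$.

As $F$ is a properness witness in $N[G*H]$, there is $u'\leq u(s_0)$ below which $D^*\cap c(\rho)$ is predense for every dense $D\in\rho\cap N$. Let $k\subseteq\bP$ be $V[G*H]$-generic with $u'\in k$. By (c), for each such $D$ the filter $G*H*k$ contains the triple of a member of $D\cap\rho$.

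This is a single statement about the generic filter, with parameters in $V$. So some $(p',\dot q',\dot u')\in G*H*k$ forces it over $V$. We may take this condition to extend the triple of $s_0$, with $p'<p(s)$ and $\omega_1^{M_{p'}}>\rho\cap\omega_1$. Let $s'\in\bS$ have $w(s')=w$ and this triple. Then (1) holds. Clause (2) holds because $E\cap\omega_1^{M_{p'}}=j_{p(s),p'}(E_m(s))$.
\end{proof}

\begin{corollary}\label{cor:dense}
Suppose $\hq\in\cF$, $t\in T$ and $m<\omega$. Then there is a position $(\hr,L)$ such that $\hq\preceq\hr$, $t\in L^{<\omega}$, and $(\hr,L)$ has a $(t(0),m)$-extension.
\end{corollary}

\begin{proof}
Let $s=t(0)$, and let $s_0$ be below every entry of $t$. Apply Lemma \ref{lem:proper} with $y=\{\hq,t\}$ to get $\rho$ and $s'$. For each dense $D\in\rho\cap N$, the countable set $D\cap\rho$ is in $N$. Let $\rho'\supseteq\rho$ be a hull that contains $\hq_\rho$, $s'$ and all these sets $D\cap\rho$ as elements. Let $L'$ be $\rho'$-generic with $s'\in L'$, and let $L=L'\cap\rho$. Then $t\in L^{<\omega}$.

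We check that $L$ is $\rho$-generic. It is upward closed in $\bS\cap\rho$. Let $D\in\rho\cap N$ be dense. The conditions that are incompatible with $s'$ or below a member of $D\cap\rho$ form a dense set in $\rho'\cap N$. So $L'$ meets $D\cap\rho$, that is, $L$ meets $D$. Given $s_1,s_2\in L$, apply this to the set of conditions that are below both or incompatible with one of them. This shows that $L$ is directed.

By Lemma \ref{lem:hull}, $(\hq_\rho,L)$ and $(\hq_{\rho'},L')$ are positions, and $\hgt(L)=\rho\cap\omega_1$. Also $\hq\preceq\hq_\rho\preceq\hq_{\rho'}$. By Lemma \ref{lem:proper}(2), $s'$ witnesses that the second position is an $(s,m)$-extension of the first.
\end{proof}

\section{Extension II: all positions can be extended}\label{sec:ext2}

Say that $f\colon\omega\to\bS$ \textbf{realizes} $\beta\in\bB$ if $f\rest n(\beta)\in A_\beta$.

\begin{lemma}\label{lem:enum}
Suppose $(\hq,K)$ is a position and $t\in T\cap K^{<\omega}$. Then there is a surjection $f\colon\omega\to K$ extending $t$ such that
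\begin{enumerate}
\item $h_f=\{b\in\bB_\hq:f\text{ realizes }\pi_{\hq,\infty}(b)\}$ is a $\cQ$-generic filter on $\bB_\hq$, and
\item $f$ is the only function from $\omega$ to $\bS$ that realizes every member of $\pi_{\hq,\infty}[h_f]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $K$ is directed, every nonempty finite sequence from $K$ is in $T$. Build $f$ by finite extensions of $t$. Alternately append the next member of $K$, and apply Definition \ref{def:position}(2) to the next dense set in $Y_\hq$. Then $f$ is onto $K$, and $h_f$ meets every dense subset of $\bB_\hq$ in $\cQ$.

Clearly $h_f$ is upward closed. Suppose $f$ realizes $\beta_1,\beta_2\in Y_\hq$, with $n(\beta_1)\leq n(\beta_2)$. Then $\{t'\in A_{\beta_2}:t'\rest n(\beta_1)\in A_{\beta_1}\}$ is nonempty and $\mH$-definable, so it is some $A_\beta$, and $f$ realizes $\beta$. This $\beta$ is the greatest lower bound of $\beta_1$ and $\beta_2$ in $\bB$. Since $\bB\in Y_\hq\prec\mH|\theta$, it is in $Y_\hq$. This proves (1).

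For (2), note that $\pi_{\hq,\infty}[h_f]$ meets every $C_{n,i}$. So it determines every ordinal $f(n)(i)$.
\end{proof}

If $\hq^+$ is a lift of $\hq$, then $\cQ$ is a rank initial segment of $\cQ^+$. So $h_f$ is also $\cQ^+$-generic.

\begin{theorem}\label{thm:extension}
Suppose $(\hq,K)$ is a position, $s\in K$ and $m<\omega$. Then $(\hq,K)$ has an $(s,m)$-extension.
\end{theorem}

\begin{proof}
For $\hr\in\cF$ and $h\subseteq\bB_\hr$, let $\Phi(\hr,h)$ be the following statement.
\begin{quote}
There is $f\colon\omega\to\bS$ realizing every member of $\pi_{\hr,\infty}[h]$ such that $(\hr,\rge(f))$ is a position with an $(f(0),m)$-extension.
\end{quote}
Suppose $U$ is adequate for $\hr$. By Remark \ref{rem:adequate}, $U$ recovers $N$, $e$, $\bS$, $\bB$ and $\langle A_\beta:\beta<\gamma\rangle$ from $\hr$, $\xi_\hr$ and $z_\hr$. The quantifiers in $\Phi$ range over complete iterates of $\hr$ and over $\omega$-sequences and countable subsets of $\bS$, all of which are in $U$. So there is one formula $\varphi$ such that for all $\hr$, $h$, and $U$ adequate for $\hr$,
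\[\Phi(\hr,h)\iff U\models\varphi(\hr,(\xi_\hr,z_\hr,h,m)).\]
Let $\varphi^*$ be given by Lemma \ref{lem:capture}. Whenever $\hr^+$ is a lift of $\hr$ and $h\subseteq\bB_\hr$ is $\cR^+$-generic,
\[
\Phi(\hr,h)\iff\cR^+[h]\models\varphi^*\bigl((\xi_\hr,z_\hr,h,m),\pi_{\hp^+,\hr^+}(\nu),\pi_{\hp^+,\hr^+}(\mu)\bigr).\tag{$\ddagger$}
\]

Suppose now that $(\hq,K)$ has no $(s,m)$-extension. Apply Lemma \ref{lem:enum} to $\langle s\rangle$ to get $f\colon\omega\to K$ with $f(0)=s$. By clause (2) of that lemma, $\Phi(\hq,h_f)$ is false. Fix a lift $\hq^+$ of $\hq$. By $(\ddagger)$, some $b\in h_f$ forces over $\cQ^+$ that the right side of $(\ddagger)$ fails for the generic filter. Let
\[\beta=\pi_{\hq,\infty}(b)\quad\text{and}\quad t=f\rest n(\beta).\]
Then $t\in A_\beta$ and $t(0)=s$.

By Corollary \ref{cor:dense}, there is a position $(\hr,L)$ with $\hq\preceq\hr$ and $t\in L^{<\omega}$ that has an $(s,m)$-extension. Apply Lemma \ref{lem:enum} to $(\hr,L)$ and $t$. This gives $f'\colon\omega\to L$ extending $t$ and a generic $h_{f'}\subseteq\bB_\hr$. The function $f'$ witnesses $\Phi(\hr,h_{f'})$.

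On the other hand, $f'$ realizes $\beta=\pi_{\hr,\infty}(\pi_{\hq,\hr}(b))$, so $\pi_{\hq,\hr}(b)\in h_{f'}$. Let $\hr^+\succeq\hq^+$ be a lift of $\hr$ as in Theorem \ref{thm:hod}(4). The map $\pi_{\hq^+,\hr^+}$ is elementary and sends the parameters of $(\ddagger)$ for $\hq$ to those for $\hr$. So $\pi_{\hq,\hr}(b)$ forces over $\cR^+$ that the right side of $(\ddagger)$ fails. Hence $\Phi(\hr,h_{f'})$ is false, a contradiction.
\end{proof}

\section{The extension satisfies \texorpdfstring{$\PFA$}{PFA}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:none}]
Let $G\subseteq\pmax$ be $V$-generic, and work in $V[G]$. In $V$ the set of positions is a surjective image of $\bR$. So it is wellorderable in $V[G]$, and every $\omega$-sequence of positions is in $V$. Fix a partition $\langle S_{\eta,n}:\eta<\omega_1,\,n<\omega\rangle$ of $\omega_1$ into stationary sets.

We build positions $(\hq_\alpha,K_\alpha)$ for $\alpha<\omega_1$, increasing in both coordinates. Once $K_\eta$ is defined, we fix an enumeration $\langle(s_{\eta,n},m_{\eta,n}):n<\omega\rangle$ of $K_\eta\times\omega$.
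\begin{itemize}
\item $(\hq_0,K_0)$ is any position. There is one by Lemma \ref{lem:hull}.
\item If $\alpha\in S_{\eta,n}$ and $\eta\leq\alpha$, then $(\hq_{\alpha+1},K_{\alpha+1})$ is an $(s_{\eta,n},m_{\eta,n})$-extension of $(\hq_\alpha,K_\alpha)$. For other $\alpha$ it is an $(s_{0,0},m_{0,0})$-extension. These exist by Theorem \ref{thm:extension}.
\item At a limit $\alpha$, we apply Lemma \ref{lem:limit} along a cofinal $\omega$-sequence.
\end{itemize}

Let $K=\bigcup_{\alpha<\omega_1}K_\alpha$ and $g=\{p(s):s\in K\}$. Both sets are directed. The function $\alpha\mapsto\hgt(K_\alpha)$ is strictly increasing and continuous, so $\hgt(K_\alpha)=\alpha$ for all $\alpha$ in some club $C$. In particular, $\sup_{p\in g}\omega_1^{M_p}=\omega_1$, and $K$ meets every $\bD_\alpha$.

Let $p\in g$ and $E\in\powerset(\omega_1)^{M_p}\setminus I_p$. There are $\eta$ and $n$ with $p=p(s_{\eta,n})$ and $E=E_{m_{\eta,n}}(s_{\eta,n})$. By Definition \ref{def:extension},
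\[(S_{\eta,n}\cap C)\setminus\eta\subseteq j^g_p(E).\]
So $j^g_p(E)$ is stationary. By Lemma \ref{lem:absorb}, there is a $V$-generic $G^*\supseteq g$ with $V[G^*]=V[G]$. By Theorem \ref{thm:BLS}(2) applied to $G^*$, an enumeration of $K$ of length $\omega_1$ belongs to $N[G^*]$.

Since $K$ is directed, all $s\in K$ have the same $w(s)$, say $(\dot\bQ,r,\dot\bP,\dot F,\dot D)$. As $g\subseteq G^*$, the set $\{\dot q(s)^{G^*}:s\in K\}$ is a directed subset of $\dot\bQ^{G^*}$. It has size at most $\omega_1$ in $N[G^*]$, so it has a lower bound. Let $H^*$ be an $N[G^*]$-generic filter containing that bound.

Now $(p(s),\dot q(s))\in G^**H^*$ for every $s\in K$, and in particular $r\in G^**H^*$. Therefore
\[\{\dot u(s)^{G^**H^*}:s\in K\}\]
is a directed subset of $\dot\bP^{G^**H^*}$ that belongs to $N[G^**H^*]$. It meets every term of $\dot D^{G^**H^*}$, because $K$ meets every $\bD_\alpha$. But $r$ forces over $N$ that there is no such set.
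\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:BLS}(3), $N[G*H]\models\ZFC$. Suppose that $\PFA$ fails there for a proper poset $\bP$ and an $\omega_1$-sequence $\vec D$ of dense sets. Let $F$ be a properness witness for $\bP$.

A name for $(\bP,F,\vec D)$ is a set, so this triple belongs to $N[G*H_{<\beta}]$ for some $\beta$, where $H_{<\beta}$ is the restriction of $H$ to the initial segment $\Qac_{<\beta}$. Since it contains $F$, this model has all the subsets of $\bP$ that $N[G*H]$ has. So $F$ is a properness witness for $\bP$ in $N[G*H_{<\beta}]$, and no directed set there meets every term of $\vec D$. The poset $\Qac_{<\beta}$ is ${<}\omega_2$-directed closed, as lower bounds in $\Qac$ can be restricted to $\beta$. A condition in $G*H_{<\beta}$ forcing these facts gives a counterexample, contrary to Theorem \ref{thm:none}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strength}]
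Let $T_0$ be $(\dagger)$ together with the existence of a minimal Nairian model. Since $N$ is a set, Theorem \ref{thm:main} shows that $T_0$ proves $\mathrm{Con}(\ZFC+\PFA)$. By Sargsyan's theorem, the consistency of a Woodin limit of Woodin cardinals implies $\mathrm{Con}(T_0)$. This gives the relative consistency of $\PFA$. If $\mathrm{Con}(\ZFC+\PFA)$ provably implied the consistency of a Woodin limit of Woodin cardinals, then $T_0$ would prove its own consistency.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:more}]
The statements about $\MM^{++}(\mathfrak c)$ and $\HOD$ are in \cite[\S2]{BLS2} and \cite[Corollary 3.5]{BLS2}. For $(*)^{++}$, let $\Gamma=\powerset(\bR)^N$. In $N[G]$ there are $\omega_2$ many reals, so $\Qac$ adds no sets of reals. Every set of reals in $N[G]$ has a name coded by a member of $\Gamma$, and so belongs to $L(\Gamma,\bR)[G]$.
\end{proof}

\end{document}
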